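\documentclass[a4paper,english,fontsize=10pt,parskip=half,abstracton]{scrartcl}
\usepackage{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\renewcommand{\phi}{\varphi}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\pcore}{\operatorname{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}
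\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}

\title{Linear groups and the\\Malle-Robinson $l(B)$-Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle
\begin{abstract}\noindent
For every $p$-block $B$ of a finite group we prove that $l(B)\le p^r$ where $l(B)$ is the number of irreducible Brauer characters of $B$ and $r$ is the sectional rank of a defect group. This was conjectured by Malle and Robinson. The proof relies on the classification of the finite simple groups and on the recent proof of Alperin's Weight Conjecture. Independently of the latter, we show that every subgroup of $\GL(n,p)$ has fewer than $p^n$ $p$-regular conjugacy classes.
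\end{abstract}

\section{Introduction}
Let $B$ be a $p$-block of a finite group with defect group $D$, and let $k(B)$ and $l(B)$ be the numbers of its irreducible ordinary and Brauer characters. In \cite{SambaleIII}, Sambale obtained bounds on $k(B)$ from the Cartan matrix of $B$, and he verified Brauer's conjecture $k(B)\le|D|$ whenever $l(B)\le 3$. Such methods depend on the size $l(B)$ of the Cartan matrix, and one would like to know how large it can be. Let $\rho(D)=p^r$ be the largest order of an elementary abelian section of $D$. As a modular counterpart of Brauer's conjecture, Malle and Robinson~\cite{MR} conjectured that
\[l(B)\le\rho(D).\]
They deduced this for $p$-solvable groups from the $k(GV)$-Theorem~\cite{GMRS}, and they checked it for many blocks of quasisimple groups, including the unipotent blocks. Hollenbach~\cite{Hollenbach} treated further blocks of exceptional groups, and a version for fusion systems appears in \cite{KLLS}. To our knowledge, no reduction to simple groups has been available.

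In this article we prove the conjecture for all primes (Theorem~\ref{main}). The bound is attained by the principal $3$-block of $J_4$. We use the classification of the finite simple groups, and we use the numerical blockwise Alperin Weight Conjecture, whose proof is contained in the preprint~\cite{AWC}.

The weight conjecture does not settle the problem even for groups $G$ with $\C_G(\pcore_p(G))\le\pcore_p(G)$. There one needs to count the $p$-regular classes of an arbitrary linear group in characteristic $p$. Estimates in this non-coprime situation were given in \cite{KR,LP,Keller,GT,GM}. In the first part we prove the sharp bound (Theorem~\ref{linear}). The main new tool is an inequality for permutation groups which allows us to pass to wreath products without any loss. The same tool then reduces the conjecture to two inequalities for quasisimple groups. These are verified in the last two sections.

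Our notation follows \cite{AKO,Habil}. Blocks are taken over an algebraically closed field $\FF$ of characteristic $p$. The number of conjugacy classes (respectively $p$-regular classes) of a group $G$ is $k(G)$ (respectively $l(G)$). Data on individual groups are taken from \cite{Atlas,ModAtlas}.

\section{Commuting pairs}

By a \emph{pair} of a finite group $G$ we mean $(x,y)\in G^2$ such that $xy=yx$ and $x$ is $p$-regular. There are $|G|l(G)$ of them. Let $N\unlhd G$, let $X\subseteq\IBr(N)$ be $G$-invariant, and let $(x,y)$ be a pair of $G/N$. We extend every $x$-invariant $\theta\in X$ to $N\langle x\rangle$ and restrict the extension to the $p$-regular elements in the coset $x$. The resulting functions are linearly independent and unique up to scalars. Let $\phi_X(x,y)$ be the trace of $y$ on their span. We write $\phi_N:=\phi_{\IBr(N)}$ and $\phi_b:=\phi_{\IBr(b)}$ for a $G$-stable block $b$ of $N$. The following is standard Clifford theory in the spirit of Gallagher~\cite{Gallagher}.

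\begin{Lemma}\label{phi}\hfill
\begin{enumerate}[(i)]
\item $|\phi_X(x,y)|$ is at most the number of $\theta\in X$ fixed by $x$ and $y$.
\item Let $N\le K\unlhd G$, and let $Y\subseteq\IBr(K)$ be the set of characters lying over $X$. For a pair $(x,y)$ of $G/K$ we have $\phi_Y(x,y)=|K:N|^{-1}\sum\phi_X(g,h)$ where $(g,h)$ runs through the pairs of $G/N$ lifting $(x,y)$.
\item $|K|\phi_K(x,y)$ is the number of pairs of $G$ lifting $(x,y)$. In particular, $\phi_K(x,y)\le\phi_{K/N}(x,y)\max\phi_N(g,h)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $y$ acts monomially, (i) holds. The space attached to $Y$ and $x$ consists of the $K$-fixed points in the direct sum of the spaces attached to $X$ and the $p$-regular lifts $g$ of $x$. Averaging traces over the coset $y$ gives (ii). For (iii) take $N=1$ in (ii).
\end{proof}

For $K=G$ we recover Nagao's inequalities $l(G)\le l(N)l(G/N)$ and $l(B)\le l(b)l(G/N)$ where $B$ covers $b$. Choosing $p\nmid|G|$ yields the corresponding statements for arbitrary commuting pairs.

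For $x,y\in S_n$ let $m(x,y)$ be the number of points moved by $\langle x,y\rangle$. We recall Mar\'oti's bound~\cite{Maroti}: if $T\le S_n$ and $n\ge3$, then $k(T)\le 3^{(n-1)/2}$.

\begin{Lemma}\label{perm}
For every $T\le S_n$ we have
\[w(T):=\frac{1}{|T|}\sum_{\substack{x,y\in T\\xy=yx}}3^{-m(x,y)/2}\le1.\]
\end{Lemma}
\begin{proof}
We argue by induction on $n$, the cases $n\le2$ being clear. Let $c:=\sqrt3$. Then $c^{n-m(x,y)}=\sum_\Delta(c-1)^{|\Delta|}$ where $\Delta$ runs through the sets of common fixed points of $x$ and $y$. If $T_\Delta$ denotes the pointwise stabilizer, we obtain
\begin{equation}\label{delta}
c^nw(T)=\frac{1}{|T|}\sum_{\Delta\subseteq\{1,\ldots,n\}}(c-1)^{|\Delta|}|T_\Delta|k(T_\Delta).
\end{equation}
Suppose that $T$ is transitive, and consider a point stabilizer $T_1$ as a subgroup of $S_{n-1}$. The empty set contributes $k(T)\le c^{n-1}$ to \eqref{delta}. The sets containing a given point contribute $(c-1)c^{n-1}w(T_1)/n$. Hence, $c^nw(T)\le c^{n-1}+(c-1)c^{n-1}=c^n$.

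Now let $\Omega$ be a proper orbit, and let $N$ be the kernel of $T$ on the complement of $\Omega$. Fix commuting $x,y\in T/N$. For $\Delta\subseteq\Omega$, at most $|N_\Delta|k(N_\Delta)$ commuting lifts of $(x,y)$ lie in $T_\Delta$ by Lemma~\ref{phi}. Expanding the contribution of $\Omega$ as in \eqref{delta}, we get $w(T)\le w(N)w(T/N)\le1$.
\end{proof}

For instance, Lemma~\ref{perm} implies $k(X\wr T)\le k(X)^n$ for every finite group $X$ with $k(X)\ge3$ (compare \cite{GG}).

Let $\kappa(A)$ be the product of the numbers $l(S)$ where $S$ runs through the composition factors of $A$ with multiplicities. Then $l(A)\le\kappa(A)\le|A|_{p'}$.

\begin{Lemma}\label{cycles}
Let $G\le A\wr S_m$, and let $K\unlhd G$ lie in the base group. Assume that $A$ is solvable or that the $m$ projections of $K$ are subnormal in $A$. If $(x,y)$ is a pair of $G/K$ such that $\langle x,y\rangle$ fixes no coordinate, then $\phi_K(x,y)\le\kappa(A)^{m/2}$.
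\end{Lemma}
\begin{proof}
We may assume that $G/K=\langle x,y\rangle$. We filter $K$ by the kernels on unions of orbits, and then by a chief series of $A$. By Lemma~\ref{phi}(iii) it suffices to treat one factor $M\le C^m$ where $C$ is a chief factor of $A$ and the action on the coordinates is transitive. Then $x$ or $y$ has at most $m/2$ cycles. Call a lift of this element $z$. We bound the number of $z$-invariant Brauer characters of $M$. If $C$ is a $p$-group, it is $1$. If $C$ is an abelian $p'$-group, it is $|\C_M(z)|\le|C|^{m/2}$. Finally, let $C=S^a$ with $S$ non-abelian simple. The projections of $M$ are products of simple factors of $C$. So $M$ is a direct product of diagonal copies of $S$ with disjoint supports. Since $z$ has at most $am/2$ orbits on these copies, the number is at most $l(S)^{am/2}$.
\end{proof}

\section{Linear groups}

In this section $q$ is a power of $p$ and $[n]:=1+q+\ldots+q^{n-1}$. Let $A\le\GL(W)$ be $p$-solvable where $W\ne0$ is a finite $\FF_p$-space. For a Hall $p'$-subgroup $A_0$, the $k(GV)$-Theorem~\cite{GMRS} gives
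\begin{equation}\label{kGV}
l(A)\le k(A_0)<k(W\rtimes A_0)\le|W|.
\end{equation}

\begin{Lemma}\label{almost}
Let $X\le\PGL(n,q)$ be almost simple with absolutely irreducible socle $S$. Then $\kappa(X)\le[n]$.
\end{Lemma}
\begin{proof}
We have $\kappa(X)=l(S)|X:S|_{p'}$. Suppose first that $S=\PSL(n,q_0)$ acts naturally, up to automorphisms. Then $q_0\le q$ and $X\le\PGL(n,q_0)$. A central element of order $o$ in $\SL(n,q_0)$ fixes $q_0^{n/o-1}$ semisimple classes. With $d:=\gcd(n,q_0-1)$ it follows that $\kappa(X)\le d\,l(S)\le q_0^{n-1}+(d-1)q_0^{n/2-1}\le[n]$.

In all other cases we claim that $l(S)|\Out(S)|_{p'}\le[n]$. Let $S$ be of Lie type of rank $r$ over $\FF_{q_0}$ in characteristic $p$. Then $l(S)\le q_0^r$. By \cite[Section~5.4]{KL} we have $q^{n-1}\ge q_0^{u}$ with the following values: $u=3/2$ for $A_1$, $u=4$ for $A_2$ and ${}^2A_2$, and $u=2r-1$ for all other types. Comparison with $|\Out(S)|$ gives the claim, where for $A_1$ one uses $\gcd(2,q_0-1)l(S)\le q_0+1$.

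For the remaining groups let $R$ be the lower bound on $n$ from \cite[Section~5.3]{KL}. If $R\ge9$, then $k(S)|\Out(S)|\le 2^R-1\le[n]$. The groups with $R\le 8$ are $A_5,\ldots,A_{10}$, $\PSL(2,t)$ for $t\in\{7,8,11,13,17\}$, $\PSL(3,4)$, $U_3(3)$, $U_4(2)$, $U_4(3)$, $\Sp(6,2)$, $\Omega^+(8,2)$, $Sz(8)$, $M_{11}$, $M_{12}$, $M_{22}$, $J_1$ and $J_2$. They satisfy $k(S)|\Out(S)|\le318$, and their representations with $[n]<318$ are checked in \cite{ModAtlas}.
\end{proof}

\begin{Lemma}\label{prim}
Let $A\le\GL(W)$ be irreducible and primitive. Then $\kappa(A)\le|W|^2/3$ and $l(A)<|W|$.
\end{Lemma}
\begin{proof}
Let $Z$ be a maximal abelian normal subgroup of $A$, and let $N:=\operatorname{F}^*(\C_A(Z))$. Every normal subgroup of $A$ acts homogeneously. Hence, $Z$ is cyclic, and $N$ is a central product of $Z$, extraspecial groups $r^{1+2m}$ for distinct primes $r$, and quasisimple groups. Consider an absolutely irreducible constituent of $W|_N$, of degree $n$ and with field of definition $\FF_q$ where $q=p^f$. Then $|W|\ge q^n$ and $Z\le\FF_q^\times$. If $A_1$ is the stabilizer of this constituent, then $A/A_1\le\operatorname{Gal}(\FF_q/\FF_p)$ and $X:=A_1/Z\le\PGL(n,q)$.

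Write $n=n_0n_1$ where $n_0$ is the product of the numbers $r^m$. Let $X_1$ be the group induced by $X$ on the product of the components, and let $X_0$ be the kernel of $X\to X_1$. Then $X_0$ embeds in a product of groups $r^{2m}.\Sp(2m,r)$ with $r\mid q-1$. For $q=3$ the symplectic group can be replaced by $O^\pm(2m,2)$. From the order formulas, the $p'$-part of the order of such a factor is at most
\begin{equation}\label{orders}
q^{2r^m-2}\text{ in general},\qquad q^{r^m-1}\text{ if $r$ is odd and $r^m\ge5$, or if }r^m\ge64.
\end{equation}
(The tightest cases are $8\le3^2$, $24\le5^2$, $640\le3^6$ and $81\cdot51840\le7^8$.) Thus, $\kappa(X_0)\le q^{2n_0-2}$.

If there are $t$ components, of degrees $d_1,\ldots,d_t$, then $\kappa(X_1)\le t!\prod[d_i]\le[n_1]$ by Lemma~\ref{almost}. Here the second inequality follows by induction from $[uv]\ge[u]q^{u(v-1)}$, noting that $d_i=2$ forces $q\ge4$. For $n_1\ge2$ we conclude that $\kappa(X)\le q^{n_1(n_0-1)}[n_1]\le[n]$. In any case $\kappa(X)\le q^{2n-2}$. Since $(q-1)f_{p'}\le q^2/3$ for all $q$, the first claim follows.

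For the second claim we may assume by \eqref{kGV} that $X$ is not $p$-solvable. Clifford theory over $Z$ and \eqref{kGV} yield
\[l(A)\le l(X)\,l(Z\rtimes A/A_1)\le l(X)\,l(\FF_q^\times\rtimes A/A_1)\le(q-1)l(X).\]
So it suffices to show $l(X)\le[n]$. This has been done for $n_1\ge2$. For $n_1=1$ it follows from \eqref{orders} unless $n=2^m$ with $2\le m\le5$. Then $X=2^{2m}.Y$ where $Y\le\Sp(2m,2)$ is non-solvable and $\pcore_2(Y)=1$.

If $m=2$, then $A_5\le Y\le S_6$ has at most three orbits on $\Irr(2^4)$. Subgroups of $S_6$ have at most $11$ classes, so $l(X)\le33\le[4]$. If $m=3$, then $Y$ is almost simple or $S\le Y\le S_6\times S_3$ with $S\in\{A_5,A_6\}$. Hence, $k(Y)\le33$ and $l(X)\le64\cdot33\le[8]$. Let $m\in\{4,5\}$, and let $\Sigma$ be the ambient symplectic or orthogonal group. Counting commuting pairs gives $k(Y)|Y|\le k(\Sigma)|\Sigma|$, and $k(Y)\le|Y|/12$ holds for non-solvable groups (see \cite{GR}). Therefore, $l(X)\le4^m\sqrt{k(\Sigma)|\Sigma|/12}\le q^{n-1}$. The tightest case is $q=3$, $m=4$, where this reads $1.2\cdot10^7\le3^{15}$.
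\end{proof}

\begin{Theorem}\label{linear}
Let $V\ne0$ be a finite vector space of characteristic $p$, and let $H\le\GL(V)$. Then $l(H)<|V|$.
\end{Theorem}
\begin{proof}
We regard $V$ as an $\FF_p$-space and use induction on $|V|$. Let $0<W<V$ be a submodule and $K:=\C_H(V/W)$. Since $\C_K(W)$ is a $p$-group, $l(H)\le l(K)l(H/K)<|W||V/W|$. By Lemma~\ref{prim} we may now assume that $H\le A\wr S_n$ acts on $V=W^n$ where $n\ge2$ and the stabilizer of the first summand induces the primitive group $A\le\GL(W)$. Let $K:=H\cap A^n$ and $T:=H/K$.

Let $(x,y)$ be a pair of $T$ and $m:=m(x,y)$. Let $K_1$ be the kernel of $K$ on the $m$ moved summands. By induction, $l(K_1)\le|W|^{n-m}$, and this is strict for $m=0$ by the reducible case. Lemmas~\ref{phi}, \ref{cycles} and \ref{prim} give
\[\phi_K(x,y)\le l(K_1)\kappa(A)^{m/2}\le|V|3^{-m/2}.\]
Since $l(H)=|T|^{-1}\sum\phi_K(x,y)$, the claim follows from Lemma~\ref{perm}.
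\end{proof}

\section{Reduction to quasisimple groups}

Let $\cF$ be the fusion system of a block $B$. We call $B$ and $\cF$ \emph{core-free} if $\pcore_p(\cF)=1$. Equivalently, there is no non-trivial strongly closed abelian subgroup. By \cite{AWC}, $l(B)$ equals the number of classes of $B$-weights. This means (see \cite[Section~IV.5]{AKO}) that
\begin{equation}\label{awc}
l(B)=\sum_Q z\bigl(\FF_{\alpha_Q}\Out_\cF(Q)\bigr)
\end{equation}
where $Q$ runs through the classes of $\cF$-centric radical subgroups, $\alpha_Q$ is the K\"ulshammer-Puig class, and $z$ counts projective simple modules.

Let $b$ be a $G$-stable block of $N\unlhd G$ with maximal Brauer pair $(T,f)$ and inertial quotient $E$. Let $G[b]\unlhd G$ consist of the elements which act on the algebra $b$ as inner automorphisms. We need the following results of Dade (see \cite{Dade,Murai}).
\begin{enumerate}[(D1)]
\item Every block $B_1$ of $G[b]$ covering $b$ is covered by a unique block of $G$.
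\item Modulo $J(\Z(b))$, the algebra $\FF G[b]b$ is $b'\otimes\FF_\gamma[G[b]/N]$ where $b':=b/J(\Z(b))b$. The blocks $B_1$ correspond to the blocks $c$ of the second factor, and $\IBr(B_1)=\IBr(b)\times\IBr(c)$. Moreover, $l(c)=l(e)$ for a Brauer correspondent $e$ of $B_1$ in $\C_{G[b]}(T)$.
\item There is a homomorphism $\C_G(T)_f\to\Hom(E,\FF^\times)$, $g\mapsto\lambda_g$, whose kernel generates $G[b]$ together with $N$. For a $p'$-element $g$, the blocks of $N\langle g\rangle$ covering $b$ have inertial quotient $\ker\lambda_g$.
\end{enumerate}
Let $B$ cover $b$. By Kessar and Stancu~\cite{KS}, the fusion systems $\cF_B$ and $\cF_b$ lie in a saturated system $\cF^*$, given by the action of $G$ on the $b$-Brauer pairs, and $\cF_b$ is weakly normal in $\cF^*$.

\begin{Lemma}\label{normal}
If $B$ is core-free, then so is $b$. Suppose that $G/N$ is a $p'$-group, and let $\cF_0:=\pcore^{p'}(\cF_b)$, $E_0:=\Out_{\cF_0}(T)$ and $\Gamma:=\Out_{\cF^*}(T)/E_0$. Then:
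\begin{enumerate}[(i)]
\item $\pcore^{p'}(\cF_B)=\cF_0$.
\item $G/G[b]$ has a normal subgroup which embeds in $\Hom(E/E_0,\FF^\times)$ with quotient $\Out_{\cF^*}(T)/E$. In particular, $|G:G[b]|\le|\Gamma|$.
\item $l(B)\le|G:G[b]|l(b)$ and $l(b)\le|G:G[b]|l(B)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The center of $\pcore_p(\cF_b)$ is strongly closed in $\cF^*$ (see \cite{Craven}), and hence in $\cF_B$. This proves the first claim. Let $(Q,f_Q)$ be a $b$-Brauer pair, and let $g\in\N_N(Q,f_Q)$ be a $p$-element. Then $g$ centralizes $\C_G(Q)/\C_N(Q)$. So it acts on the twisted group algebra which (D2) attaches to $f_Q$ through a homomorphism into $\FF^\times$, that is, trivially. Thus, $g$ fixes every block of $\C_G(Q)$ covering $f_Q$. It follows that both $\cF_B$ and $\cF_b$ have index prime to $p$ in $\cF^*$, and (i) holds. Applying (i) to $N\langle g\rangle$ gives $E_0\le\ker\lambda_g$ in (D3). Now (ii) follows from the Frattini argument. By (D2), $l(B_1)=l(b)$, and Clifford theory yields (iii).
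\end{proof}

In this situation $\Gamma$ can be computed on any characteristic centric subgroup of $T$. The systems $\cF_B$ and $\cF_0$ have the same centric radical subgroups. Hence, \eqref{awc} implies
\begin{equation}\label{omega}
l(B)\le\max_{\Delta\le\Gamma}k(\Delta)\cdot\omega(\cF_0)\qquad\text{where}\qquad\omega(\cF_0):=\sum_Q\max_\beta z\bigl(\FF_\beta\Out_{\cF_0}(Q)\bigr).
\end{equation}

\begin{Lemma}\label{nilp}
Let $\cF$ be a core-free saturated fusion system on $D$ with a normal subsystem $\cE$ on $T$. Suppose that there is a chain of strongly closed subgroups from $T$ to $D$ with abelian factors. Then $\C_\cF(T)$ is nilpotent.
\end{Lemma}
\begin{proof}
By \cite{Henke}, $R:=\C_D(\cE)$ is strongly closed and contains the focal subgroup of $\C_\cF(T)$. We have $R\cap T=\Z(\cE)=1$. If $R\ne1$, then the first non-trivial intersection of $R$ with the chain is abelian and strongly closed. Hence, $R=1$.
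\end{proof}

For a block $b$ of a quasisimple group $L$ let $A(b)$ be the stabilizer of $b$ in $\Aut(L)$ modulo the automorphisms which are inner on $b$. This is a section of the solvable group $\Out(L)$. We put $a(b):=|A(b)|_{p'}$. If $p\nmid|\Z(L)|$, then a Hall $p'$-subgroup of $A(b)$ is induced by some group $G\unrhd L$ with $p'$-quotient, since the obstruction in $\operatorname{H}^3$ vanishes after inflation to a suitable $p'$-group. So $a(b)$ can be estimated by Lemma~\ref{normal}(ii).

\begin{Definition}
A core-free block $b$ of a quasisimple group $L$ with defect group $D\ne1$ is \emph{good} if $a(b)\le\rho(D)/3$, and $l(B)\le\rho(D)$ for every block $B$ covering $b$ in a group $G\unrhd L$ such that $G/L$ is a $p'$-group.
\end{Definition}

\begin{Lemma}\label{peel}
Let $b$ be a good $K$-stable block of $L\unlhd K$ with defect group $D$. Let $B_1$ be a $K$-stable block of $K[b]$ covering $b$, and let $B$ be the block of $K$ covering $B_1$. Then $l(B)\le\rho(D)l(B_1)/l(b)$.
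\end{Lemma}
\begin{proof}
Let $\xi$ be one of the $l(B_1)/l(b)$ simple modules of the block $c$ in (D2). Modulo $J(\Z(b))$ and the annihilator of $\xi$, the algebra $\FF K_\xi b$ becomes $R\otimes\operatorname{End}_\FF(\xi)$ where $R$ is a crossed product of $b'$ with the solvable group $K_\xi/K[b]$. It suffices to show that $R$ has at most $\rho(D)$ simple modules.

Every $g\in K_\xi$ maps to an element $u_g\otimes v_g$ with $u_g\in R^\times$ unique up to scalars. For $g\in\C_K(L)$ the element $u_g$ is a scalar. Taking the preimage of a Hall $p'$-subgroup of $K_\xi/L\C_K(L)$, we obtain a central extension $G\unrhd L$ with $p'$-quotient and a homomorphism $\FF Gb\to R$. Its image $R_0$ is the part of $R$ graded by a Hall $p'$-subgroup of $K_\xi/K[b]$. Since every $p$-regular class of a solvable group meets a Hall $p'$-subgroup, Clifford theory over $b'$ shows that $R_0$ has at least as many simple modules as $R$. The twisted group algebra which (D2) attaches to $G[b]$ maps to the scalars. So by (D1), $R_0$ is a quotient of a single block of $G$. As $b$ is good, the claim follows.
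\end{proof}

\begin{Theorem}\label{reduction}
Suppose that all core-free $p$-blocks of positive defect of quasisimple groups are good. Then $l(B)\le\rho(D)$ for every $p$-block $B$ of a finite group with defect group $D$.
\end{Theorem}
\begin{proof}
Let $B$ be a counterexample in a group $G$ such that $|D|$, and then $|G:\pcore_{p'}(\Z(G))|$, is minimal. By the reductions of Fong-Reynolds and K\"ulshammer-Puig, every block covered by $B$ is $G$-stable, and every $N\unlhd G$ with $D\cap N=1$ is central. Let $P:=\pcore_p(\cF_B)$ with Brauer pair $(P,e_P)$. Every centric radical subgroup contains $P$. Thus, \eqref{awc} gives the same value for $B$ and for the block $e_P$ of $\N_G(P,e_P)$. By minimality, $P=\pcore_p(G)$.

We show first that $P=1$. Let $N:=\C_G(P)$, $T:=D\cap PN$ and $P_0:=P\cap\Phi(T)$. The Frattini argument gives $P_0\unlhd G$. The block of $PN$ covered by $B$ dominates a unique block of $PN/P_0$. A $p'$-element centralizing $T/P_0$ centralizes $T$, so it lies in $N$. Therefore, this block is covered by a unique block of $G/P_0$. The latter has $l(B)$ simple modules and defect group $D/P_0$. By minimality, $P_0=1$. Hence, $P$ is elementary abelian and a direct factor of $T$. If $P\ne1$, we apply minimality to $N/P$ and Theorem~\ref{linear} to $G/N\le\GL(P)$. This gives the contradiction
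\[l(B)\le\rho(T/P)\,l(G/N)\le\rho(T/P)|P|=\rho(T)\le\rho(D).\]

So $B$ is core-free, and $N:=\operatorname{F}^*(G)$ is the product of the $p'$-group $\Z(G)$ and the components $L_1,\ldots,L_t$. Let $b$ and $b_i$ be the blocks of $N$ and $L_i$ covered by $B$. Then $b$ has defect group $T=D_1\times\ldots\times D_t$ with $D_i:=D\cap L_i\ne1$. Each $b_i$ is core-free by Lemma~\ref{normal}, and therefore good. Let $\rho_i:=\rho(D_i)$, and observe that $\prod\rho_i\le\rho(D)$.

Let $K$ be the kernel of the action of $G$ on the components. Then $K/N$ is solvable, and $I:=G[b]$ is the intersection of the groups $K[b_i]$. For $I\le H\unlhd K$ let $B_H$ be the block of $H$ covered by $B$ (it is unique by (D1)). The subsystem $\pcore^{p'}(\cF_b)$ is normal in the core-free fusion system of $B_I$ (see \cite{Craven}). By Lemma~\ref{nilp}, the Brauer correspondent of $B_I$ in $\C_I(T)$ is nilpotent. Hence, $l(B_I)=l(b)=\prod l(b_i)$ by (D2).

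Let $(x,y)$ be a pair of $G/K\le S_t$. Let $J$ be the set of indices moved by $\langle x,y\rangle$, and let $H:=\bigcap_{i\in J}K[b_i]$. By (D2) there is an equivariant decomposition $\IBr(B_H)=Y\times X$ with $Y:=\prod_{i\in J}\IBr(b_i)$. We pass from $I$ to $H$ by applying Lemma~\ref{peel} once for every $i\notin J$. This shows $|X|\le\prod_{i\notin J}\rho_i$. Two lifts of $x$ and $y$ have at most $\prod_{i\in J}l(b_i)^{1/2}$ common fixed points on $Y$, because every orbit on $J$ has length at least $2$. Finally, $K/H$ embeds in $\prod_{i\in J}A(b_i)$. Lemmas~\ref{phi} and \ref{cycles} give
\[|\phi_{B_K}(x,y)|\le\prod_{i\notin J}\rho_i\prod_{i\in J}\bigl(l(b_i)a(b_i)\bigr)^{1/2}\le3^{-|J|/2}\prod_{i=1}^t\rho_i.\]
Now Lemma~\ref{perm} implies $l(B)\le\prod\rho_i\le\rho(D)$, a contradiction.
\end{proof}

\section{Groups of Lie type in non-defining characteristic}

In the last two sections $b$ is a core-free block of a quasisimple group $L$ with defect group $D\ne1$, and $\rho:=\rho(D)$. Note that $D$ is non-abelian and $\pcore_p(L)=1$. We let $B$ be a block covering $b$ in an extension of $L$ by a $p'$-group, and we use $\cF_0$ and $\Gamma$ as in Lemma~\ref{normal}. We begin with two local lemmas.

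\begin{Lemma}\label{indexp}
Let $p>2$, and let $A$ be an abelian subgroup of index $p$ in $D$. Then $l(B)\le|D:\Phi(D)|+z$ where $z$ is the summand of \eqref{awc} belonging to $A$. If $\rho=p^2$, then $l(B)\le\rho$. If $\rho=9$, then also $|\Gamma|\le2$.
\end{Lemma}
\begin{proof}
Let $\cF:=\cF_B$ and $E:=\Out_\cF(D)$. We use the description of the essential subgroups in \cite{Oliver} and \cite[Section~2]{COS}. Every centric radical subgroup $Q<D$ is essential. If $Q\ne A$, then $Q$ is $\Z(D)\langle x\rangle$ or $\Z_2(D)\langle x\rangle$ with $x\notin A$, and $\pcore^{p'}(\Out_\cF(Q))\cong\SL(2,p)$. The class of $Q$ in $D$ is determined by $x\Phi(D)$, and its stabilizer $E_Q$ in $E$ is isomorphic to $\N_{\Out_\cF(Q)}(U)/U$ where $U:=\Out_D(Q)$.

The diagonal torus of $\SL(2,p)$ induces all automorphisms of $Q/(Q\cap A)\cong D/A$. Thus, $C:=\C_{E_Q}(D/A)$ is isomorphic to $\Out_\cF(Q)/\SL(2,p)$. Projective simple modules lie over the Steinberg module, so $Q$ contributes at most $k(C)$ to \eqref{awc}. By coprime action we may choose $x$ such that $C$ is the stabilizer of $x\Phi(D)$ in $E$. Different classes of $Q$ give different non-trivial orbits. The subgroup $D$ contributes at most $k(E)$. Altogether, the subgroups different from $A$ contribute at most $k(D/\Phi(D)\rtimes E)\le|D:\Phi(D)|$ by the $k(GV)$-Theorem.

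If $\rho=p^2$ and $A$ is essential, then $\pcore^{p'}(\Aut_\cF(A))\cong\SL(2,p)$. In this case $A$ is counted in the same way by an element of $A\setminus\Phi(D)$.

Now let $\rho=9$. Since $\cF_0$ is core-free, it has an essential subgroup, and so $E_0\ne1$. If $|D|>27$, then $A$ is characteristic and a $3'$-subgroup of $\Out(D)$ has order at most $4$. If $|D|=27$, then $\cF_0$ has two essential subgroups and $E_0\le\GL(2,3)$ contains two distinct reflections. Hence, $E_0$ has index at most $2$ in every $3'$-subgroup normalizing it.
\end{proof}

Let $p>2$, $e\mid p-1$ and $w\ge p$, and let $q$ be a prime power of order $e$ modulo $p$. For $e>1$ let $\cF(e,w)$ be the $p$-fusion system of $\GL(ew,q)$, and for $e=1$ that of $\PSL(w,q)$. We assume that the underlying group $S$ is non-abelian, and we put $\cF_0(e,w):=\pcore^{p'}(\cF(e,w))$. The diagonal subgroup $T\le S$ has rank $w$ if $e>1$, rank $w-1$ if $e=1$ and $p\nmid w$, and rank at least $w-2$ otherwise. By \cite{Ruiz}, $\cF_0(e,w)$ has index $e$ in $\cF(e,w)$ and induces the reflection group $W_0=G(e,e,w)$ on $T$. Apart from the case $\PSL(3,q)$, which is covered by Lemma~\ref{indexp}, $T$ is characteristic in $S$. The normalizer of $W_0$ acts on the simple head of $T$ as a subgroup of $\FF_p^\times G(e,1,w)$, up to triality for $(p,e,w)=(3,2,4)$. Therefore,
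\begin{equation}\label{out}
\text{every $p'$-subgroup of $\Out(\cF_0(e,w))$ has order at most }p-1.
\end{equation}

\begin{Lemma}\label{factor}
Suppose that $e>1$ or $p\nmid w$. Then $(p-1)\omega(\cF_0(e,w))\le\rho(S)/\sqrt3$.
\end{Lemma}
\begin{proof}
By \cite{AF}, the subgroups $Q$ which carry weights are products $\prod R^{u_R}$ of basic subgroups $R=R_{\gamma,\mathbf c}$ of weight $p^{\gamma+|\mathbf c|}$. The outer automizer of $Q$ is $\prod\Out(R)\wr S_{u_R}$ with $\Out(R)=\Sp(2\gamma,p).Z_e\times\prod_i\GL(c_i,p)$. Projective simple modules lie over the Steinberg module of the product $\Lambda$ of the groups $\Sp(2\gamma,p)$ and $\SL(c_i,p)$. So for every cocycle their number is at most $l(\Out(Q)/\Lambda)$. The groups $\Out(R)$ of weight $p^j$ have altogether $ep^j$ characters modulo $\Lambda$. Hence, for $\cF(e,w)$ the sum of the numbers $l(\Out(Q)/\Lambda)$ is at most $L_e(w)$ where
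\[\sum_{w\ge0}L_e(w)x^w=\prod_{j\ge0}P(x^{p^j})^{ep^j}\]
and $P$ is the generating function of the $p$-regular partitions. The dual group of $Z_e$ permutes these $ep^j$ characters freely. Thus, an element of order $j$ fixes at most $L_{e/j}(w/j)$ of the characters counted by $L_e(w)$. Since $\log P$ has non-negative coefficients, $L_e(w)/e$ is non-decreasing in $e$. By Clifford theory,
\begin{equation}\label{sum}
(p-1)\omega(\cF_0(e,w))\le\frac{p-1}{e}\sum_{j\mid\gcd(e,w)}j^2L_{e/j}(w/j)\le\sum_{j\mid\gcd(e,w)}jL_{p-1}(w/j).
\end{equation}
Let $e>1$, so that $\rho(S)\ge p^w$. For $c\ge3$ there are at most $c^v$ $c$-multipartitions of $v$ (see \cite{Olsson}). For $p\ge5$ this gives $L_{p-1}(v)\le1.03(p-1)^v$, and \eqref{sum} is at most $1.55(p-1)^w<p^w/\sqrt3$. For $p=3$ and $w=3,\ldots,9$ the right hand side of \eqref{sum} equals $14$, $38$, $56$, $147$, $218$, $455$, $752$. Evaluating the series at $x=1/2$ gives $L_2(v)\le23\cdot2^v$, which settles $w\ge10$.

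Let $e=1$, so that $\rho(S)\ge p^{w-1}$. Evaluation at $x=1/2$ gives $L_1(w)\le5\cdot2^w$. This suffices unless $p=3$ and $w\in\{4,5,7,8\}$. There $L_1(w)=7$, $11$, $30$, $46$.
\end{proof}

For the rest of this section $L$ is a central quotient of $\bG^F$ where $\bG$ is simple and simply connected over $\FF_q$ and $p\nmid q$. Let $b$ lie in $\cE_p(\bG^F,s)$ for a $p'$-element $s$. Let $\bG\le\widetilde\bG$ be a regular embedding, let $\widetilde b$ be a block of $\widetilde\bG^F$ covering $b$, and let $\bH$ be the centralizer in $\widetilde\bG^*$ of the corresponding lift of $s$. We recall some facts (see \cite{CE} for background).
\begin{enumerate}[(L1)]
\item Let $\bM$ be dual to the smallest Levi subgroup containing $\C^\circ_{\bG^*}(s)$, and let $\bG$ be exceptional or $p=2$. By \cite{BDR}, $b$ has the same defect groups, fusion system and number of simple modules as a block of a $p'$-extension of $\bM^F$, modulo $\Z(\bG)^F_p$. The blocks of the components of $\bM^F$ covered by it are isolated. Since $b$ is core-free, $\Z(\bM)^F_p=\Z(\bG)^F_p$.
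\item For $\bG$ classical and $p>2$, $\widetilde b$ has the fusion system of a unipotent block of the dual of $\bH$ (see \cite[Theorem~1.4]{En13}).
\item Lusztig induction commutes with restriction to $p$-regular elements. Hence, as in \cite{GH}, $l(\widetilde b)$ is at most the number of characters of $\widetilde b$ in the series of $s$ and of the elements $st$ where the $p$-element $t$ has maximal centralizer in its coset modulo $\Z^\circ(\C_\bH(t))^F_p$, taking one $t$ per non-trivial coset. If $p$ is good for $\bH$, only the series of $s$ is needed. The total number of unipotent Brauer characters for $p=3$ is $28$, $72$, $150$ in adjoint types $E_6$, $E_7$, $E_8$, and it is $162$ for $E_8$ and $p=5$ (see \cite{GH2}).
\end{enumerate}

\begin{Proposition}\label{classical}
If $p>2$ and $\bG^F$ is classical, then $b$ is good.
\end{Proposition}
\begin{proof}
Up to isogeny and a central torus, $\bH^F$ is a product of general linear and unitary groups and at most two symplectic or orthogonal groups. For a unipotent block of weight $w\ge p$ of such a factor, $\pcore^{p'}$ of the fusion system is some $\cF_0(e,w)$ modulo the center (see \cite{CE,An,Ruiz}). Smaller weights give abelian defect groups.

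Let $p\nmid|\Z(\bG)^F|$. As $b$ is core-free, the Sylow $p$-subgroup of $\Z(\bH)^F$ is no larger than that of $\Z(\widetilde\bG)^F$. By (L2) and Lemma~\ref{normal}(i),
\begin{equation}\label{product}
\cF_0=\cF_0(e_1,w_1)\times\ldots\times\cF_0(e_t,w_t)\qquad\text{with $e_i>1$ or $p\nmid w_i$.}
\end{equation}
Now let $p\mid|\Z(\bG)^F|$. We take $\widetilde\bG^F=\GL(n,\epsilon q)$ and $\bH^F=\prod_{i=1}^u\GL(w_i,(\epsilon q)^{j_i})\le\widetilde\bG^F$. Then $\widetilde b$ has the fusion system of $\bH^F$. The $p$-elements of $\Z(\bH)^F$ of determinant $1$ must be central in $\bG^F$, so there are at most $(q-\epsilon)_p$ of them. This forces $u=1$, or $u=2$ and $p\nmid w_1w_2j_1j_2$. In both cases $\cF_0$ is the product of the systems $\cF_0(1,w_i)$. Thus, \eqref{product} holds, or $\cF_0=\cF_0(1,w)$ with $p\mid w$.

Assume \eqref{product}. The heads of the $t$ diagonal subgroups are pairwise non-isomorphic simple modules for the product of the reflection groups. So $\Gamma$ permutes the factors. By \eqref{out} and Mar\'oti's bound, its subgroups have at most $(p-1)^t3^{t/2}$ classes. Since $\omega$ is submultiplicative on direct products, \eqref{omega} and Lemma~\ref{factor} give $l(B)\le\rho$. The group $\Gamma$ is solvable, because $\Out(L)$ and $\cF_b/\cF_0$ are. Solvable subgroups of $S_t$ have order at most $3^{t-1}$ by \cite{Dixon}. Hence, $a(b)\le(p-1)^t3^{t-1}\le p^{3t}/3\le\rho/3$.

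Finally, let $\cF_0=\cF_0(1,w)$ with $p\mid w$. The case $w=3$ is Lemma~\ref{indexp}. Otherwise $a(b)\le p-1$ and $\rho\ge p^{w-2}$. For $w=p\ge5$, Lemma~\ref{indexp} gives $l(B)\le p^2+(p-1)k(S_p)\le p^{p-2}$. Let $w\ge2p$. Let $b^+$ be a block covering $b$ in the group of elements of $\widetilde\bG^F$ whose determinant has $p'$-order. By the Bonnaf\'e-Rouquier equivalence, $l(b^+)$ is at most the number of unipotent Brauer characters of $\SL(w,(\epsilon q)^{j_1})$. This is at most $k(S_w)+w_pk(S_{w/p})$ by \cite{KT,Denoncin}. Applying Lemma~\ref{normal}(iii) twice, we obtain
\[l(B)\le(p-1)^2\bigl(k(S_w)+w_pk(S_{w/p})\bigr)\le p^{w-2}.\]
The tightest case is $p=3$, $w=6$ with $68\le81$.
\end{proof}

\begin{Proposition}\label{exceptional}
If $p>2$ and $\bG^F$ is exceptional, then $b$ is good.
\end{Proposition}
\begin{proof}
For ${}^2B_2$ and ${}^2G_2$ the Sylow $p$-subgroups are abelian. For $G_2$, ${}^3D_4$ and ${}^2F_4$ we have $p=3$ and $\rho=9$, and $D$ has an abelian maximal subgroup. So Lemma~\ref{indexp} applies. In the other types we use (L1). Then $\cF_0$ is the direct product of the systems $\pcore^{p'}$ belonging to the components of $\bM^F$ modulo their centers. If all components are classical, the proof of Proposition~\ref{classical} applies. Here a factor $\cF_0(1,w)$ with $p\mid w$ occurs only in $E_6$ for $p=3$, and it is then the only factor and $w\in\{3,6\}$. If some component is not classical, then the others do not contribute to $D$. A component ${}^3D_4$ is handled as above.

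Thus, $\cF_0$ comes from an isolated block of a component $\bM_1$ of type $F_4$, $E_6$, $E_7$ or $E_8$. These blocks are listed in \cite{En00,KM13,KM23} (see \cite{CE} for good primes). The associated cuspidal pair provides a characteristic abelian subgroup $A$ of $D$ such that $D/A$ is a Sylow $p$-subgroup of the relative Weyl group $W=\Aut_{\cF_b}(A)$. Let $n$ be the rank of $A$.

Suppose that $|W|_p=p$. If $n=2$, then $\rho=9$ and Lemma~\ref{indexp} applies. Let $n\ge3$. A direct factor of $p'$-order of the reflection subgroup of $W$ would give a direct factor of $A$ which is normal in $\cF_b$, by the description of the essential subgroups in Lemma~\ref{indexp}. So the reflection subgroup $W_1$ is irreducible. According to the lists, $W_1$ has type $B_3$ or $B_4$ if $p=3$, and type $A_7$, $A_8$, $D_8$, $E_6$, $E_7$, $E_8$ or $G_{31}$ if $p\ge5$. In all cases $|\Gamma|\le2(p-1)$, so $a(b)\le p^n/3$. Moreover, $|D:\Phi(D)|\le p^{n-1}$. In Lemma~\ref{indexp} we have $z\le|W_1|/9$ for $p=3$, and $z\le2(p-1)k(W_1)$ for $p\ge5$. Both bounds are at most $p^n-p^{n-1}$. Hence, $l(B)\le p^n\le\rho$.

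Now let $|W|_p>p$. Then $p\mid q-\epsilon$ for a sign $\epsilon$, and $p=3$ except for the principal $5$-block of $E_8(q)$. We show $a(b)l(b)\le\rho$ and $a(b)\le\rho/3$. This suffices by Lemma~\ref{normal}(iii). There are three cases.

(a) $W=W(F_4)$ and $\rho\ge81$. The block of $\bM_1^F$ is the principal block of $F_4(q)$ or $E_6^{-\epsilon}(q)$, or the unipotent block of $E_8(q)$ labelled by $D_4$. By \cite{En00,KM23} it contains at most $30$ unipotent characters, and (L3) adds nine characters from a centralizer of type $A_2A_2$, $A_2^3$ or $E_6A_2$. So it has at most $39$ simple modules. The group $W$ has index $2$ in its normalizer modulo $3$-elements, and the extra coset interchanges the two classes of reflections. This coset is not induced by automorphisms of $E_7(q)$ or $E_8(q)$. The $3$-fusion system of $F_4(q)$, which is also that of $E_6^{-\epsilon}(q)$, is simple (see \cite{OR}). Hence, in the principal cases $|\Gamma|\le2$ if $\bM_1=\bG$, and $\Gamma=1$ otherwise. In the last case $A(b)$ is cyclic and its $3'$-part embeds in $\Hom(W,\{\pm1\})$. So always $l(b)\le39$ and $a(b)\le2$.

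(b) $\bG^F=E_6^\epsilon(q)$, and $\bH$ has type $E_6$ or $A_5A_1$. Then $\rho\ge3^5$, and $l(b)\le3\cdot28$ by (L3). Let $F_0$ be the Frobenius map of the prime field and $\iota$ the Chevalley involution. We choose $F$ to be a power of $F_0$, composed with $\iota$ if $\epsilon=-1$. The group $\langle F_0,\iota\rangle$ covers a Hall $3'$-subgroup of $\Out(L)$. It acts on the standard torus $\mathbf T$ by power maps and centralizes the Tits group, which supplements $\mathbf T^F$ in its normalizer. The cuspidal pair is $(\mathbf T,\lambda)$ with $\lambda^2=1$. A $3'$-element whose exponent is congruent to $1$ modulo $3$ centralizes $D$ and the stabilizer of $\lambda$ modulo $\ker\lambda$. By (D3) it is inner on $b$. Hence, $a(b)\le2$.

(c) $n$ is the rank of $\bM_1$, and either $n=7$ and $\bH$ has type $E_7$, $D_6A_1$, $A_7$ or $A_3^2A_1$, or $n=8$ and $\bH$ has type $E_8$, $D_8$, $E_7A_1$, $D_5A_3$, $A_7A_1$ or $A_4^2$. Both $\Hom(W,\FF^\times)$ and the relevant part of $\N_{\Aut(A)}(W)/W$ are $2$-groups, of exponents at most $2$ and $4$. Since $\Out(L)$ is abelian with a cyclic subgroup of index at most $2$, Lemma~\ref{normal}(ii) gives $a(b)\le16$. By (L3), $l(b)\le100$ for $n=7$, where we allow a factor $2$ if $\C_{\bG^*}(s)$ is disconnected. For $n=8$ we get $l(b)\le300$. The largest count occurs for $E_7A_1$, where the $152$ unipotent characters are supplemented by twice those of $A_5A_2$ and of the rational forms of $A_2^3$. Thus, $a(b)l(b)\le3^n\le\rho$.
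\end{proof}

\begin{Proposition}\label{two}
If $p=2$, then $b$ is good.
\end{Proposition}
\begin{proof}
We use (L1) and ignore the components of $\bM^F$ whose block has central defect. Isolated $2$-blocks of classical groups are principal (see \cite{CE}).

Assume first that all remaining blocks are principal. Let $S_1,\ldots,S_t$ be the corresponding simple groups, and let $\cE$ be the product of their $2$-fusion systems. Then $\cE$ is characteristic in $\cF_b$, and its underlying group has abelian quotient in $D$. By Lemma~\ref{nilp}, $\Gamma$ is a section of $\Out(\cE)$. By \cite{BMO}, the outer automorphisms of the fusion system of $S_i$ are induced by automorphisms of a simple group of Lie type in odd characteristic. Field and diagonal automorphisms of odd order centralize a Sylow $2$-subgroup modulo inner automorphisms. So this outer automorphism group is a $2$-group unless $S_i=P\Omega^+(8,q')$, where triality contributes a factor $3$.

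If $\bG$ is classical, then $\Z(\bM)^F_2=\Z(\bG)^F_2$ implies $t\le2$. If $\bG$ is exceptional, three isomorphic components would have type $A_1$ and give too large a center. At most one component has type $D_4$. Consequently, $|\Gamma|\le3$, and $\Gamma=1$ if no $S_i$ has type $D_4$. By \cite{MR}, the principal block of $S_i$ satisfies the conjectured bound. The principal block of $P\Omega^+(8,q')$ has at most $28$ simple modules, while a Sylow $2$-subgroup has a section $2^8$. Extensions by $2$-groups do not increase $l$. Using Lemma~\ref{normal}(iii) for the $2'$-extension in (L1) and for $B$, and noting that $9\cdot28\le2^8$, we obtain $l(B)\le\rho$. Also $a(b)\le|\Gamma|\le\rho/3$.

Now let the block $c$ of some component be non-principal. The condition on $\Z(\bM)^F_2$ shows that there is no further component and that $c$ has defect group $D$. We use the lists in \cite{En00,KM13} and the defect groups from \cite{Ruh}. If $c$ is unipotent, then $D$ is dihedral or an extension of a homocyclic group of rank $2$ by a Sylow $2$-subgroup of $W(G_2)$. Then $\Aut(D)$ is a $2$-group and $l(c)\le\rho$ by \cite{MR}. If $c$ is not unipotent and not of maximal defect in its series, then $D$ is semidihedral or wreathed, $\Aut(D)$ is a $2$-group and $l(c)\le3$. In both cases $\Gamma=1$, and $b$ is good.

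Otherwise $D$ is a Sylow $2$-subgroup of a subsystem subgroup of the type of $\bH$, modulo $\Z(\bG)^F_2$. For the split and unitary forms, (L3) gives the following bounds.
\[\begin{array}{c|ccccccc}
\bH&A_2&A_2A_2&A_2^3&A_5A_2&A_8&A_4^2&E_6A_2\\\hline
l(c)\le&3&9&27&66&30&49&400\\
\rho\ge&2^2&2^4&2^6&2^8&2^8&2^8&2^{10}
\end{array}\]
(For $E_6A_2$ the first factor contributes $30$ unipotent characters and at most $22$, $30$ and $34$ characters from $A_5A_1$, $A_3A_1^2$ and $A_1^4$.) If $F$ permutes factors, they count as one factor, with $l\le3$ and $\rho\ge2^2$ for $A_2$, and $l\le7$ and $\rho\ge2^4$ for $A_4$. It remains to control $\Gamma$.

Except for $A_5A_2$, $E_6A_2$ and $A_2^3$, the group $D$ is a product of at most two iterated wreath products of a semidihedral or wreathed group with $Z_2$. Then $\Aut(D)$ is a $2$-group and $\Gamma=1$.

For $A_5A_2$ and $E_6A_2$ we have $D=D_1\times D_2$ where $D_2$ is semidihedral or wreathed. By the Krull-Schmidt theorem, $\Aut(D)$ fixes the central involution $u$ of $D_2$. The Brauer correspondent of $c$ in the centralizer of $u$ is not isolated. By (L1), its fusion system is that of a Levi subgroup with components $A_5A_1$ or $E_6A_1$. An $\cF^*$-automorphism of $D$ of odd order preserves the subsystem of $\PSL(6,\pm q)$ or $E_6^\pm(q)$ on $D_1$. The automorphism group of this subsystem is a $2$-group by \cite{BMO,Kon}. As $\Aut(D_2)$ is a $2$-group too, $\Gamma=1$.

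Finally, let $\bH^F$ have three factors of type $A_2$. Then $|\Gamma|\le3$, and the $27$ characters of $\widetilde b$ in the series of $s$ form a basic set. If $\C_{\bG^*}(s)$ is disconnected, its component group permutes the factors, $l(b)=17$ and $l(B)\le51$. Otherwise $l(b)=27$, and we may assume that $B$ is obtained from an automorphism $\sigma$ of order $3$ in $A(b)$. If $\sigma$ permutes the factors, it fixes three members of the basic set, and $l(B)=17$. If not, then $\sigma$ centralizes $D$ and fixes the basic set, so $l(B)=3l(b)$. By \eqref{awc}, $\sigma$ then fixes all weights of $b$. But $\lambda_\sigma\ne1$ in (D3) permutes the weights with vertex $D$ non-trivially, since the inertial quotient is cyclic. So this case does not occur.
\end{proof}

\section{The remaining groups}

\begin{Proposition}\label{defining}
If $L$ is a central quotient of a simply connected group of Lie type in characteristic $p$, then $b$ is good.
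\end{Proposition}
\begin{proof}
Let $S:=L/\Z(L)$ have rank $r$ over $\FF_q$. Here $D$ is a Sylow $p$-subgroup and $\cF_b$ is the fusion system of $L$. So the relative rank is at least $2$. Suppose that $S\ne\PSL(3,q)$. Root subgroups give $\rho\ge q^{r+1}$ for $B_2$, $A_3$ and ${}^2A_3$, and $\rho\ge q^{r+2}$ otherwise (with the usual convention for ${}^2F_4$). We have $l(S)\le q^r$, and for $\PSL(4,\pm q)$ the product of $l(S)$ with the number of outer diagonal automorphisms is at most $q^3+q+2$. The known orders of $\Out(S)$ now give $l(B)\le l(S)|\Out(S)|_{p'}\le\rho$ and $a(b)\le\rho/3$.

For $S=\PSL(3,q)$ we have $a(b)\le q^2/3\le\rho/3$. The centric radical subgroups are $D$ and two subgroups $Q$ of order $q^2$. The diagonal torus of $\pcore^{p'}(\Aut_{\cF_B}(Q))\cong\SL(2,q)$ acts regularly on the non-trivial elements of $Q/\Phi(D)$. So the proof of Lemma~\ref{indexp} applies and gives $l(B)\le|D:\Phi(D)|=q^2$.
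\end{proof}

\begin{Proposition}\label{rest}
If $L/\Z(L)$ is alternating, sporadic or ${}^2F_4(2)'$, or if $L$ is an exceptional covering group, then $b$ is good.
\end{Proposition}
\begin{proof}
For $p=2$ the groups not covered by Proposition~\ref{defining} have an outer automorphism group of $2$-power order. So $a(b)=1$, and $l(B)=l(b)\le\rho$ by \cite{MR} and the known Brauer characters.

Let $p>2$. Since $D$ is non-abelian, one checks that $a(b)\le2$. For alternating groups $D$ is a Sylow $p$-subgroup of $S_{pw}$ with $w\ge p$, so $\rho\ge p^w$. By \cite{Olsson}, $l(B)$ is at most twice the number of $(p-1)$-multipartitions of $w$. For $p\ge5$ this is at most $2(p-1)^w\le p^w$. For $p=3$ and $w=3,\ldots,7$ it is $20$, $40$, $72$, $130$, $220$, and in general it is at most $24\cdot2^w$.

In the remaining finitely many groups the character tables show that $|D|=p^3$ or $D$ is a Sylow $p$-subgroup. In the first case Lemma~\ref{indexp} applies. If $|D|>p^3$, then every almost simple group with socle $L/\Z(L)$ has at most $\rho$ $p$-regular classes, and hence $l(B)\le\rho$.
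\end{proof}

\begin{Theorem}\label{main}
Let $B$ be a $p$-block of a finite group whose defect groups have sectional rank $r$. Then $l(B)\le p^r$.
\end{Theorem}
\begin{proof}
By the classification of the finite simple groups and Propositions~\ref{classical}--\ref{rest}, every core-free block of positive defect of a quasisimple group is good. Now the claim follows from Theorem~\ref{reduction}.
\end{proof}

\end{document}
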